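\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defin}[lem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\BB{\mathbb B}
\def\cA{\mathcal A}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\pa{\partial}
\def\id{\mathrm{id}}
\def\bh{\mathbf h}

\title{Structurally Stable Diffeomorphisms without Axiom A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that every closed manifold of dimension at least $13$ carries a $C^\infty$ diffeomorphism that is $C^r$ structurally stable for all large $r$, including $r=\infty$, and does not satisfy Axiom A. Thus the stability conjecture of Palis and Smale, proved by Ma\~n\'e for $r=1$, is false in high regularity. The example has a compact invariant set without periodic points, near which every perturbation is even $C^1$-conjugate to it. As a consequence, a structurally stable diffeomorphism can have a Lyapunov unstable Milnor attractor.
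\end{abstract}

\section{Introduction}
Two questions on the persistent behaviour of smooth systems lie behind this paper:
\begin{itemize}
\item Does every $C^r$ structurally stable diffeomorphism satisfy Axiom A? (\cite{PS})
\item Can the Milnor attractor remain Lyapunov unstable under all small perturbations? (Yu.~Ilyashenko, see \cite{ISh}, \cite{Oku})
\end{itemize}

The stability conjecture of Palis and Smale says that structural stability is equivalent to Axiom A together with strong transversality. Sufficiency is due to Robbin \cite{Rob} and Robinson \cite{Rob2}. Necessity was proved for $r=1$ by Ma\~n\'e \cite{Man}, and for flows by Hayashi \cite{Hay}. For $r\ge2$ fewer perturbations are allowed, so stability is a weaker assumption; see \cite{Puj} for a discussion of this problem. The $C^1$ proofs rest on the closing lemma \cite{Pug} and its relatives. Smooth closing lemmas hold in some special classes \cite{AI}, and fail for some Hamiltonian flows \cite{Her} and on the punctured torus \cite{Gut}.

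The second question meets the same obstacle. Shilin \cite{Shi} showed that unstable Milnor attractors are locally generic. Okunev \cite{Oku} showed that they are not generic among $C^r$ partially hyperbolic skew products with circle fiber and orientation-preserving fiber maps. He replaced the missing $C^r$ connecting lemma by the monotonicity of one-dimensional maps. One may ask whether some such substitute is always available.

We show that it is not: there is non-hyperbolic recurrence that no $C^r$-small perturbation can change. This answers the first question negatively for large $r$ in dimension at least $13$. The same example has an unstable Milnor attractor. We do not estimate $r$, and we say nothing about $r=2$ or about surfaces. Our result is incompatible with the proof of the $C^r$ stability conjecture announced in the preprint \cite{Gao}.

The proof adapts several ideas from elsewhere:
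\begin{itemize}
\item a system that simulates itself and corrects its own errors, as in the automata of G\'acs \cite{Gac} and the tilings of \cite{DRS};
\item cancellation of systematic errors by products of conjugates, as in dynamical decoupling \cite{VKL} and the inverse-free Solovay--Kitaev algorithm \cite{BG};
\item approximation of diffeomorphisms by products of shears and by renormalized iterates (\cite{AL}, \cite{Tur});
\item insertion of a plug into a flow box (\cite{Wil}, \cite{Sch}).
\end{itemize}

\section{Definitions and results}
Let $X$ be a closed manifold.

\begin{defin}
A diffeomorphism $f$ of $X$ is \emph{$C^r$ structurally stable} if every diffeomorphism in some $C^r$-neighborhood of $f$ is topologically conjugate to $f$. It satisfies \emph{Axiom A} if its non-wandering set $\Omega(f)$ is hyperbolic and the periodic points are dense in $\Omega(f)$.
\end{defin}

\begin{defin}[\cite{Mil}]
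The \emph{Milnor attractor} $A_M(f)$ is the smallest closed set that contains $\omega(x)$ for Lebesgue-almost every $x$. A closed invariant set is \emph{Lyapunov stable} if forward orbits that start sufficiently close to it stay in any prescribed neighborhood of it.
\end{defin}

\begin{thmA}
For every $d\ge13$ there is $r_0$ such that every closed $d$-manifold carries a $C^\infty$ diffeomorphism $f$ which
\begin{itemize}
\item is $C^r$ structurally stable for all $r_0\le r\le\infty$;
\item violates both parts of Axiom A: the set $\Omega(f)$ is not hyperbolic, and the periodic points are finite in number and not dense in it.
\end{itemize}
\end{thmA}

\begin{corB}
For this $f$, every diffeomorphism in a $C^{r_0}$-neighborhood of $f$ has a Lyapunov unstable Milnor attractor.
\end{corB}

Both statements follow from a local rigidity theorem. Let $\BB(R)\subset\RR^d$ be the open ball of radius $R$ centered at $0$.

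\begin{thmC}
Let $d\ge13$. There are $r\in\mathbb N$, numbers $0<M<R_*$ and a $C^\infty$ diffeomorphism $F$ of $\RR^d$, equal to the translation $x\mapsto x+Me_d$ outside $\BB(2R_*)$, with the following properties.
\begin{enumerate}
\item $F$ has no periodic points.
\item There is a point $z_*$ and an open ball $U$ such that every point of $U$ has a bounded forward orbit that accumulates at $z_*$. There are also points arbitrarily close to $z_*$ whose forward orbits tend to infinity.
\item Every diffeomorphism sufficiently $C^r$-close to $F$ and equal to $F$ outside $\BB(19R_*)$ is conjugate to $F$ by a $C^1$ diffeomorphism. The conjugacy has bounded displacement and is the identity outside a cylinder around the $x_d$-axis.
\end{enumerate}
\end{thmC}

\section{Sketch of the proof}
The map $F$ is a long composition of maps taken from a finite list. It cyclically permutes many vertical columns and pushes everything else up. When a point passes from one column to the next, its local coordinates are transformed by a diffeomorphism close to the identity, called a gate. We choose the sequence of gates so that the first return map, on a ball of small radius of order $\rho$, is almost a rescaled copy of $F$. A periodic orbit then produces a periodic orbit of smaller period, which is absurd.

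Now perturb $F$. The rescaling shrinks the high-order Taylor terms of the perturbation and magnifies the low-order ones. There are only finitely many low-order terms, and each gate is used many times with almost the same error. So we can insert products of gates that equal the identity when there is no perturbation, and that cancel these terms, up to a change of coordinates, when there is one (Section~\ref{s:err}).

The counter that selects the gates is perturbed as well, and its error may be different at each step. We therefore use two counters. No operation looks closely at both of them, and each one runs a sequence that cancels the errors of the other (Sections~\ref{s:F} and~\ref{s:ren}). As a result, renormalization contracts perturbations.

The contraction is stronger than the distortion of orbits that travel from one scale to the next (Section~\ref{s:out}). This lets us solve the linearized conjugacy equation by a series over the scales.

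\section{Notation}
\begin{description}
\item[$x=(x',x_d)$.] We call $x_d$ the \emph{height}. A map or a vector field is \emph{horizontal} if it preserves the height.
\item[$\RR^d=\mathbb C^4\times\RR^{d-8}$.] The four complex coordinates $P_0,P_1,P_2,Q$ are called \emph{dials}. The others are the \emph{real coordinates}; they include the height.
\item[$\rho$] is a small parameter with $1/\rho\in10\ZZ$. Most objects depend on it. Constants in $O(\cdot)$ may depend on everything except $\rho$ and the perturbation. \emph{Bounded} maps or fields are bounded in every $C^j$ norm uniformly in $\rho$. \emph{Fixed} means independent of $\rho$.
\item[$k,K,B$.] The integer $k$ is large depending on $d$, the integer $K$ is large depending on $k$, and $B$ is an integer of order $\rho^{-K}$.
\item[$c,C$] denote exponents that may change from line to line. The exponents $C$ depend only on $d$, and the exponents $c$ only on $d$ and $k$. We take $K$ larger than all $c$ that occur, so $O(\rho^{-c})=o(B)$.
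\item[$\ph^*e=(D\ph)^{-1}\,e\circ\ph$] is the pullback of a vector field, and $\ph_*=(\ph^{-1})^*$.
\item[$\|\cdot\|_j$, $\|\cdot\|_{j,\kappa}$] are the $C^j$ norm and the $C^j$ norm on $\BB(\rho^\kappa)$.
\item[$\cP_m$, $j^m$] are the space of polynomial vector fields of degree at most $m$ and the Taylor polynomial of degree $m$ at $0$.
\end{description}
After $k$ and $K$ we choose the smoothness $r$, then the size $\delta$ of the perturbations (a high power of $\rho$), then a precision $\rho^N$ much smaller than $\delta$. The parameter $\rho$ is chosen last. A quantity is \emph{negligible} if these choices of $\delta$ and $N$ make it smaller than any prescribed power of $\rho$.

\section{Preliminaries}
We begin with two facts from calculus.

\begin{lem}\label{l:chain}
Let $f_1,\dots,f_n$ be diffeomorphisms whose derivatives, and those of their inverses, are bounded. Suppose that along the orbit of $x$ all compositions $f_j\circ\dots\circ f_i$ and their inverses have first derivative at most $A$. Then their second derivatives are $O((nA)^C)$. If each $f_i$ is changed by $\delta$ in $C^2$ and $\delta(nA)^C$ is small, the $2$-jets of $f_j\circ\dots\circ f_1$ at $x$ change by $O(\delta(nA)^C)$.
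\end{lem}
\begin{proof}
The second derivative, and the deviations of the orbit and of its derivatives, satisfy linear recurrences up to quadratic terms. The propagators are the derivatives of the compositions. Apply variation of constants and induction on $j$.
\end{proof}

\begin{lem}\label{l:lin}
Let $\Phi_i=f_i\circ\Phi_{i-1}$, $1\le i\le n$, be embeddings of a ball. Suppose that $n$, the inverse radius of the ball, and the derivatives of $\Phi_i^{\pm1}$ up to order $r+3$ are at most a power of $1/\rho$. Let $A\ge1$ bound the operators $\Phi_i^*$ on $C^r$ and $C^{r-1}$. Replace $f_i$ by $f_i\circ(\id+h_i)$, where $\|h_i\|_r\le\delta$ and $\delta$ is a sufficiently high power of $\rho$. Then on a slightly smaller ball $\Phi_n$ is replaced by $\Phi_n\circ(\id+u)$, where
\[
\|u\|_r=O(nA\delta),\qquad \Big\|u-\sum\Phi_{i-1}^*h_i\Big\|_{r-1}\le\delta^{3/2}.
\]
If the $h_i$ depend on a parameter and $\|\dot h_i\|_{r-1}\le\delta'$, then
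\[
\|\dot u\|_{r-1}=O(nA\delta'),\qquad \Big\|\dot u-\sum\Phi_{i-1}^*\dot h_i\Big\|_{r-2}\le\delta^{1/2}\delta'.
\]
\end{lem}
\begin{proof}
The map $\id+u$ is the composition of the maps $\Phi_{i-1}^{-1}\circ(\id+h_i)\circ\Phi_{i-1}$. Each of them differs from $\id+\Phi_{i-1}^*h_i$ by a smooth function of $(x,h_i(\Phi_{i-1}x))$ that vanishes to second order in the second argument. Next, $(\id+a)\circ(\id+b)=\id+a+b+(a\circ(\id+b)-a)$. The last term is $O(\|a\|_r)$ in $C^r$ and $O(\|a\|_r\|b\|_r)$ in $C^{r-1}$. This gives the first two estimates. Differentiating the same identities gives the other two.
\end{proof}

The \emph{model fields} are of three types:
\[
\text{0: }\ \pa_i;\qquad
\text{1: }\ L=(\ln2)\,x_j\pa_j\ \text{ or }\ L=\tfrac\pi2(x_j\pa_{j'}-x_{j'}\pa_j);\qquad
\text{2: }\ x_iL,
\]
where in type 2 the index $i$ is not an index of $L$. An \emph{elementary map} is the time-one map of a bounded field that involves only the real coordinates and one dial, and is supported in a fixed ball in these variables.

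A \emph{gate} is a product of at most $C$ elementary maps that is supported in a fixed ball of $\RR^d$ and equals $\id+O(\rho)$ in every $C^j$. We also require that on a fixed neighborhood of $0$ it equals its \emph{model}, which is either the identity or $\exp(\pm\rho Y)$ with $Y$ of type 0 or 2.

\begin{lem}\label{l:gates}
Let $Y$ be of type 0 or 2.
\begin{enumerate}
\item[(a)] There is a gate with model $\exp(\rho Y)$ whose support, and the supports of whose factors, have any prescribed small radius.
\item[(b)] If $Y$ is horizontal and $\chi\in C_c^\infty(\RR)$ equals $1$ near $0$, there is a horizontal gate equal to $\exp(\rho\chi(x_d)Y)$ on $\{|x'|\le20\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E_{li}$ be the shear that adds $x_i$ to $x_l$. Take distinct real coordinates $i,l,l'$ with $l,l'\ne d$. Since $[E_{ll'},E_{l'i}]=E_{li}^{\pm1}$, the shear $E_{li}$ is an iterated commutator of four shears that move only $x_l$ and $x_{l'}$. Multiply the field of each by a bump function of the real coordinates and of one dial, using all four dials. These maps do not move the dials, and one of them is trivial whenever some dial is large. So the commutator $E$ has compact support, and it equals $E_{li}$ near $0$.

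Up to inverses, $\exp(\rho\chi x_iL)$ is the commutator of $E_{li}$ with $\exp(\rho\chi x_lL)$, and $\exp(\rho\chi\pa_l)$ is its commutator with $\exp(\rho\chi\pa_i)$. Use $E$ in place of $E_{li}$ and cut off the second map in the real coordinates. Small bumps give (a), and large bumps give (b), when all indices of $Y$ are real coordinates. Four horizontal real coordinates suffice.

For other indices, conjugate by a signed permutation in $SO(d)$, horizontal in case (b). It is a product of quarter turns, each involving at most one dial, and these can be cut off outside a ball containing the support.
\end{proof}

A \emph{standard set} consists of one gate for each $Y$ of type 0 or 2, and their inverses. Fix bump functions $0\le\chi_1,\chi_2\le1$ equal to $1$ near $0$, with $\chi_1$ supported in $[-1,1]$ and $\chi_2=1$ on $[-1,1]$. The alphabet $\cA_0$ consists of the following maps and their inverses:
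\begin{itemize}
\item the identity and a standard set supported in $\BB(1/2)$;
\item the gates of Lemma~\ref{l:gates}(b) for all horizontal $Y$, with $\chi=\chi_2$;
\item the gates of Lemma~\ref{l:gates}(b) for horizontal $Y$ of type 0, with $\chi=\chi_1$;
\item the \emph{lift} $\tau=\exp(\rho\chi_3(x_d)\pa_d)$.
\end{itemize}
To define $\chi_3$, fix an integer $R\ge100$ larger than the radii of the supports of these gates and their factors. It depends only on $d$, and all later gates will have smaller supports. Take $0\le\chi_3\le1$ equal to $1$ for $|x_d|\le3R$ and to $0$ for $|x_d|\ge4R-1$. The model of $\tau$ is $\exp(\rho\pa_d)$.

A \emph{letter} is a gate, a lift $\tau^{\pm1}$, or one of two symbols $\sigma^{\pm1}$ called \emph{shifts}, whose map is the identity. Put $\omega(\sigma^{\pm1})=\pm1$ and $\omega=0$ for other letters. The letters of a word are applied from left to right. The maps of its prefixes are its \emph{frames}. The formal inverse of $w$ is $\bar w$. A word is \emph{null} if its map is the identity of $\RR^d$ and the sum of $\omega$ over it is zero. A word is \emph{tame} if its length is $O(\rho^{-c})$, the exponent sum of $\tau$ in each prefix is $O(1)$, and its frames $\ph$ satisfy:
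\begin{enumerate}
\item[(T1)] $\ph^{\pm1}$ have Lipschitz constants $O(\rho^{-c})$ on $\RR^d$;
\item[(T2)] $\ph(0)=O(\rho^\kappa)$ for some $\kappa>0$; on a fixed neighborhood of $0$ the maps $\ph$ and $\rho^c(D\ph)^{-1}$ are bounded.
\end{enumerate}
A composition of $c$ such frames again satisfies (T1) and (T2).

\begin{lem}\label{l:real}
Let $Y$ be a model field, $t=O(1)$ and $N\in\mathbb N$. There is a word of length $O(\rho^{-2})$ in a standard set whose frames and their inverses have bounded derivatives, and whose model is $\exp(t'Y)$ with $|t'-t|\le\rho^N$. The models of its frames are $O(\rho)$-close to the flow of $Y$ on bounded sets. If $d$ is not an index of $Y$, it is not an index of any gate used.
\end{lem}
\begin{proof}
The commutator of $\exp(t_j\pa_i)$ with $\exp(\rho x_iL)$ is $\exp(\rho t_jL)$. Take here $L=(\ln2)x_l\pa_l$. The commutator of the result with the gate for $\pa_l$, or for $x_lL'$, is the flow of that field for the time $t_{j+1}=\rho(2^{\rho t_j}-1)\asymp\rho^2t_j$. Starting with $t_0=\rho$, we obtain words of bounded length for the times $t_j$ (types 0 and 2) or $\rho t_j$ (type 1).

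The commutator of $\id+O(a)$ and $\id+O(b)$ is $\id+O(ab)$ in every $C^j$. So the actual map of each of these words differs from the identity by $O(\text{its time})$. Expand $t$ greedily in these times, using each $O(\rho^{-2})$ times.
\end{proof}

In particular, the $\rho^{-2}$-th power of the first commutator is a word with model exactly $\exp L$. This is a doubling of one coordinate or a quarter turn.

\section{Small copies of diffeomorphisms are words}
Let $f$ be the time-one map of a bounded time-dependent field supported in a fixed ball. Put $f_\rho(x)=\rho f(x/\rho)$ and $y=x/\rho$. Let $\Sigma=\{|x'|\le1\}$. Let $Z$ be the word for a quarter turn in the plane $(x_1,x_d)$, written in the gates supported in $\BB(1/2)$.

\begin{lem}\label{l:copy}
For any $r$ and $N$ there is a word of length $O(\rho^{-c})$ in the gates of $\cA_0$ with the following properties.
\begin{enumerate}
\item[(a)] On $\Sigma$ its map is $\rho^N$-close to $f_\rho$ in $C^r$, and the frames and their inverses have derivative $O(\rho^{-c})$.
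\item[(b)] It splits into \emph{pieces} $w$ or $Zw\bar Z$, where $w$ consists of horizontal gates. The frames at the ends of pieces are $O(\rho)$-close to the identity on $\Sigma$.
\item[(c)] In the coordinate $y$, on any fixed ball, the frames are $O(1)$. The derivatives of the frames and their inverses up to order $r+3$ are $O(1/\rho)$, and so are the norms of the pullbacks on $C^j$, $j\le r$.
\end{enumerate}
\end{lem}
\begin{proof}
Step 1. We decompose the field, working in the coordinate $y$. It equals $Y'+Z^*Y''$ with $Y',Y''$ horizontal. Consider one component $\phi\,\pa_j$ of a horizontal field, and choose $i\ne j,d$. Put $\beta=\rho\ln2$, $\psi=\phi/\beta$ and
\[
Y_0=(\pa_j\psi)\pa_i-(\pa_i\psi)\pa_j,\qquad Y_1=Y_0-\beta\psi\,\pa_j .
\]
Then $\phi\,\pa_j=Y_0-Y_1$. The field $Y_0$ is divergence free, and $Y_1$ preserves the density $e^{\beta y_i}$. Hence $Y_1$ is the pullback of a divergence-free field by the map $y_j\mapsto e^{\beta y_i}y_j$, which is the $\rho^{-1}$-th power of a gate. Both divergence-free fields are horizontal, supported in a fixed ball, and $O(1/\rho)$ in every $C^j$.

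Expand them in Fourier series on the cube of side $20/\rho$. The terms have the form $u\cos(\langle n,y\rangle+\alpha)$ with $u$ horizontal and $u\perp n$. For every $j$ the sum of their $C^j$ norms is $O(1/\rho)$. Drop the terms with $|n|>\rho^{-\kappa}$, where $\kappa>0$ is small depending on $r$. This causes an error smaller than any power of $\rho$. Multiply the remaining terms by $\chi_1(x_d)$, which equals $1$ on the support of the original fields. Up to such an error, on $\{|x'|\le2\}$ our field becomes a sum of $O(\rho^{-2d})$ pullbacks of fields
\begin{equation}\label{e:shear}
\chi_1(x_d)\,u\cos(\langle n,y\rangle+\alpha).
\end{equation}

Step 2. Let $S(t)$ be the product of the time-$t/2$ flows of the summands, followed by the same flows in reverse order. For every $j$ there are reals $\alpha_1,\dots,\alpha_l$, independent of the fields, such that $S(\alpha_1t)\cdots S(\alpha_lt)$ agrees with the flow of the sum to order $t^j$ \cite{Yos}. Time dependence is included by treating time as an extra variable. With the step $t=\rho^2$, Taylor's formula bounds the error of one step by $O((t/\rho)^j)=O(\rho^j)$ in every $C^i$. Inside a step all partial products are $\id+O(\rho)$. So it remains to realize the flow of \eqref{e:shear}.

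Step 3. After a horizontal rotation, $u$ is parallel to $e_2$ and $n=(n_1,0,\dots,0,n_d)$. Put $z=y_2+iy_3$. The map $G:z\mapsto e^{i\langle n,y\rangle}z$ is a product of two flows of type 2. The one with factor $x_d$ is an exact power of a gate, since $1/\rho\in10\ZZ$. The other is such a power followed by a word from Lemma~\ref{l:real}.

Conjugate the translation of $z$ by $\chi_1a$ with $G$, and the translation by $\chi_1\bar a$ with $G^{-1}$. The product adds $2\chi_1\operatorname{Re}(ae^{i\langle n,y\rangle})$ to $y_2$, as required.

The horizontal rotation and the translations are given by Lemma~\ref{l:real} to any polynomial precision. In the words for these translations we use the gate with $\chi_1$ as the outermost translation of each commutator. All other gates in $w$ have the cutoff $\chi_2$.

For $|x_d|\ge1$ the gates with $\chi_1$ are trivial, so $w$ cancels. At such a height the other gates are their models with $\rho$ replaced by $\rho\chi_2(x_d)$. At all heights, orbits from $\Sigma$ stay in $\{|x'|\le20\}$. Each frame is a product of $O(1)$ maps with bounded derivatives and of a map of the same form as $G$, with $|n|=O(\rho^{-\kappa})$. This gives (a)--(c).
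\end{proof}

\section{Errors can be cancelled}\label{s:err}
While a word $w=g_1\dots g_n$ is read, we keep track of a \emph{position} $p$ in a cyclic group and a \emph{phase} $\theta$ in a torus. Each letter $g$ adds $\omega(g)$ to $p$ and a constant vector $\nu$ to $\theta$. An \emph{error} is a family of vector fields $e(g,p,\theta)$ near $0\in\RR^d$. Its norms are taken jointly in $(\theta,x)$, with the maximum over $g$ and $p$. If each letter $g$ is replaced by $g\circ(\id+e)$, then to first order $w$ is replaced by $w\circ(\id+E(w))$, where
\[
E(w)=E(w,p,\theta)=\sum_j\ph_{j-1}^*\,e(g_j,p_{j-1},\theta_{j-1}).
\]
Here $\ph_j$ are the frames and $p_j,\theta_j$ the current position and phase. Thus $E(ww')=E(w)+w^*E(w')$. Coordinate changes $\id+v(p,\theta)$ produce the error $g^*v(p+\omega(g),\theta+\nu)-v(p,\theta)$, which we call a \emph{coboundary}. Coboundaries telescope along words.

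The aim of this section is the following statement.

\begin{prop}\label{p:corr}
Let $\cA$ be a finite alphabet, $s\in\mathbb N$ and $0<\kappa<1$. There are a finite alphabet $\cA'$, numbers $r,\kappa'>0$, and tame words $W_g$, $g\in\cA$, over $\cA'$ of a common length $n$, such that:
\begin{enumerate}
\item[(a)] $W_g$ has the same map on $\RR^d$ and the same sum of $\omega$ as $g$. It contains lifts only if $g$ is a lift, and shifts only if $g$ is a shift. The position takes only the values $p$ and $p+\omega(g)$.
\item[(b)] Let $|\nu|=O(\rho^K)$. For every error $e$ on $\cA'$ there are polynomial fields $v(p,\theta)$ of fixed degree, linear in $e$, with coefficients $O(\rho^{-c}\|e\|_{r,\kappa'})$ in $C^s$, such that
\[
\big\|E(W_g,p,\theta)-g^*v(p+\omega(g),\theta+n\nu)+v(p,\theta)\big\|_{s,\kappa}=O(\rho^{kK-c})\,\|e\|_{r,\kappa'} .
\]
\end{enumerate}
\end{prop}

We first show that the error of a null word can be fed into any linear operator. Then we show that the errors of null words determine $e$ up to a coboundary. In the three lemmas below, errors do not depend on $\theta$.

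\begin{lem}\label{l:sum}
For any $r,m$ there are a constant $A$ and a compact set of $(m+1)$-jets at $0$ of orientation-preserving local diffeomorphisms, not required to fix $0$, with the following property. For every linear $\Theta:\cP_r\to\cP_m$ and every $n\ge A(1+\|\Theta\|)$ there are $\psi_1,\dots,\psi_n$ in this set with $\Theta=\sum_ij^m\circ\psi_i^*$.
\end{lem}
\begin{proof}
Let $S$ be the set of all operators $j^m\circ\psi^*$. We claim that a linear functional that is nonnegative on $S$ is zero. Take $\psi=a+tA_0\psi_0$ with $\psi_0(0)=0$ and $\det A_0>0$, multiply by $t$ and let $t\to0^+$. The functional is then nonnegative on the operator
\[
e\mapsto j^m\big((D\psi_0)^{-1}A_0^{-1}e(a)\big).
\]
Matrices of positive determinant generate all matrices as a convex cone. So the functional vanishes on the operators $e\mapsto e_i(a)\,j^m(\psi_0^*\pa_1)$. By the flow box theorem, $\psi_0^*\pa_1$ is an arbitrary field not vanishing at $0$. These operators span the whole space, and the claim follows.

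Hence $0$ is interior to the convex hull of a finite set $S_0\subset S$. Also, $S$ is a smooth image of a connected manifold, and no nonzero functional is constant on it. So its tangent vectors span the space, and a finite sum of copies of a compact part of $S$ contains a ball. Longer sums contain balls of any radius. Finally, an operator of norm at most $n/A$ is within a bounded distance of a sum of exactly $n$ elements of $S_0$. A fixed number of further summands absorbs this discrepancy.
\end{proof}

\begin{lem}\label{l:oper}
Let $w$ be a tame null word and let $\Theta:\cP_{m'}\to\cP_m$, $m\le m'$, have norm $O(\rho^{-c})$. For every $N$ there are $r,\kappa'>0$ and a tame null word $w_\Theta$, made of copies of $w$ and of gates from a standard set, with
\[
j^mE(w_\Theta)=\Theta\big(j^{m'}E(w)\big)+O(\rho^N\|e\|_{r,\kappa'}).
\]
After padding by identity letters, its length does not depend on $\Theta$.
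\end{lem}
\begin{proof}
Let $\Delta$ be the word with model $2\cdot\id$. Take $\lambda=2^{-l}\asymp\rho^{2\kappa'}$. Here $\kappa'$ is so small that $\lambda^{-m'}$ and the Lipschitz constants of $\Delta^{\pm j}$, $j\le l$, are $O(1/\rho)$.

For a field $E$ put $E_\lambda(x)=\lambda^{-1}E(\lambda x)$, so that $(\lambda\psi)^*E=\psi^*E_\lambda$. On bounded sets $E_\lambda$ differs from its Taylor polynomial of degree $r-1$ by $O(\lambda^{r-1}\|E\|_r)$ in $C^r$. The operator $j^{r-1}E_\lambda\mapsto\Theta(j^{m'}E)$ has norm $O(\rho^{-c})$. For large $r$, Lemma~\ref{l:sum} therefore gives $O(\rho^{-c})$ jets $\psi_i$ such that $\sum j^m(\lambda\psi_i)^*E$ equals $\Theta(j^{m'}E)$ to the required precision.

Fields of type 1 generate $\mathfrak{gl}_d$. The field $x_ix_j\pa_j$ has a nonzero component in each of the two irreducible summands of the quadratic fields, and the quadratic fields generate all higher degrees. So every orientation-preserving jet fixing $0$ is a product of flows of types 1 and 2. The number of factors and their times are bounded on compact sets of jets. Approximate these flows by Lemma~\ref{l:real}, apply $\bar\Delta^l$, and then translate by $\lambda\psi_i(0)$. We get a tame word $\gamma_i$ with the jet of $\lambda\psi_i$, to any polynomial precision.

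For a null word $u$ put $[\Theta]u=\prod_i\gamma_iu\bar\gamma_i$. This is a null word, and up to an admissible remainder
\[
j^mE([\Theta]u)=\Theta\big(j^{m'}E(u)\big)+j^mE([\Theta]\emptyset).
\]
Let $[-1]$ denote this construction for the operator $-j^m$. In the word
\[
w_\Theta=([\Theta]w)\cdot[-1]\big(([\Theta]\emptyset)([-1]\emptyset)\big)
\]
the unwanted terms cancel.
\end{proof}

\begin{lem}\label{l:rigid}
Let $\cA$ be a finite alphabet and $m,N\in\mathbb N$. Add two suitable standard sets to $\cA$. Then there are $m'$, polynomial fields $v_p$ linear in $e$ and of size $O(\rho^{-c}\|e\|)$, and for each $g\in\cA$ a list of $O(1)$ tame null words $w$, such that
\[
\big|j^m\big(e(g,p)-g^*v_{p+\omega(g)}+v_p\big)\big|=O\Big(\rho^{-c}\max_w|j^{m'}E(w,p)|+\rho^N\|e\|\Big),
\]
where $\|e\|=\|e\|_{m'+1,1/2}$. These words obey the restrictions on lifts, shifts and positions in Proposition~\ref{p:corr}(a).
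\end{lem}
\begin{proof}
Write $\approx$ for equality of Taylor coefficients at $0$ up to the right-hand side, in all degrees up to some large order. A translation by $\rho$ mixes degree $j'$ into degree $j<j'$ with a factor $O(\rho^{j'-j})$. So each use of it lowers that order by at most $N+c$, and we take $m'$ large enough. All triangular systems below have inverses of norm $O(1)$ after at most one division by $\rho$. Hence $c$ does not depend on $m$. Subscripts on errors denote homogeneous parts.

In the first standard set, let $t_i$ be the gate for $\pa_i$ and $\Delta_i$ the word that doubles $x_i$. Put $\Delta=\Delta_1\cdots\Delta_d$. The operator $\Delta^*$ multiplies degree $j$ by $2^{j-1}$. We will use the following observation:
\begin{equation}\label{e:noinv}
(\gamma^*-1)E\approx0\ \text{ for }\gamma=\Delta,t_1,\dots,t_d\quad\Longrightarrow\quad E\approx0 .
\end{equation}
Indeed, $\Delta$ controls all degrees except $1$, and the $t_i$ control degree $1$.

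Step 1: local relations. Let $u$ be a word equal to the identity on a fixed ball around $0$. Take the second standard set supported in this ball, and write each $\gamma$ of \eqref{e:noinv} in it. Then $u\gamma\bar u\bar\gamma$ is null, and
\[
(1-\gamma^*)E(u)=E(u\gamma\bar u\bar\gamma)-E(\gamma\bar\gamma)-\gamma^*E(u\bar u).
\]
Putting these three null words in our lists, we get $E(u)\approx0$. Hence $E(u')\approx E(u'')$ for each of the finitely many pairs of words with the same model used below. Subtracting a coboundary does not change the errors of null words. We subtract several, and $v_p$ is the sum of the corresponding fields. It depends only on the errors of the first standard set at the position $p$.

Step 2: doublings. Subtract a coboundary so that $j^{m'}E(\Delta)$ is linear. Since $\Delta_i$ commutes with $\Delta$, each $E(\Delta_i)$ is then linear up to $\approx$. We also have
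\[
(\Delta_l^*-1)E(\Delta_i)\approx(\Delta_i^*-1)E(\Delta_l).
\]
For $j\ne l$ remove the monomial $x_l\pa_j$ from $E(\Delta_l)$ by a linear coboundary. By this relation it disappears from all $E(\Delta_i)$. Thus $E(\Delta_l)\approx\sum_i\alpha_{li}x_i\pa_i$.

Step 3: translations. Let $t=t_i$. The relation $t\Delta=\Delta tt$ gives
\[
E(t)+(t^*-1)E(\Delta)\approx\Delta^*(1+t^*)E(t).
\]
In degree $j\ge1$ the coefficient of $E(t)_j$ is $1-2^j$. By descending induction $E(t)$ is constant up to $\approx$. Degree $0$ gives $\sum_l\alpha_{li}\approx0$. For $l\ne i$ the relation $t\Delta_l=\Delta_lt$ gives $\rho\alpha_{li}\pa_i\approx(\Delta_l^*-1)E(t)$, and the right side is a multiple of $\pa_l$. So all $\alpha_{li}\approx0$ and $E(t_i)\approx a_i\pa_i$. The coboundary of $\rho^{-1}\sum a_ix_i\pa_i$ removes these terms. Now $E(t_i)\approx E(\Delta_i)\approx0$.

Step 4: gates of type 2. Let $G$ have the model $\exp(\rho x_iL)$, and put $E=E(G)$. The relation $\Delta G=GG\Delta$ gives $\Delta^*E\approx E+G^*E$. The operator $G^*-1$ raises the degree. So $E_0\approx E_1\approx0$, and the higher terms are $O(|E_2|)$ up to $\approx$. Since $G$ commutes with $\prod_{l\ne i}\Delta_l$, the monomials of $E_2$ not divisible by $x_i$ are $\approx0$.

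The word $J=t_iG\bar t_i\bar G$ has the model $\exp(\rho^2L)$ and the error $E(J)\approx t_i^*E-J^*E$. Therefore
\[
E(J)_1\approx\rho\,\pa_iE_2+O(\rho^2|E_2|).
\]
The model of $S=J^{\rho^{-2}}$ is an integer matrix. So $t_lS$ has the same model as $S$ followed by a product of the $t_j^{\pm1}$. This gives $(t_l^*-1)E(S)\approx0$ for all $l$, whence $E(S)_1\approx0$. On the other hand, $E(S)_1=\sum_{j<\rho^{-2}}(J^j)^*E(J)_1$. After multiplication by $\rho^2$, this sum of operators on linear fields tends to $\int_0^1(\exp tL)^*dt$. The limit is invertible, because the eigenvalues of $\operatorname{ad}L$ are real or lie in $i[-\pi,\pi]$. Hence $E(J)_1\approx0$, so $E_2\approx0$ and $E\approx0$.

Step 5: other letters. Any other gate, and a lift, has the same model as a standard gate or the empty word, so Step 1 applies. For the shift $\sigma$, add to its list $\sigma\bar\sigma$ and the words $\sigma w\bar\sigma$ for all $w$ used in Steps 1--4. Then the conclusions of those steps hold at both $p$ and $p+1$. The null words $\sigma\gamma\bar\sigma\bar\gamma$ and $\sigma\bar\sigma$ now give $(\gamma^*-1)E(\sigma)\approx0$, and \eqref{e:noinv} applies. The case of $\bar\sigma$ is symmetric.
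\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:corr}]
First let $e$ be independent of $\theta$. By Lemma~\ref{l:rigid} and the Hahn--Banach theorem,
\[
j^m\big(e(g,p)-g^*v_{p+\omega(g)}+v_p\big)=-\sum_w\Theta_w\big(j^{m'}E(w,p)\big)+O(\rho^N\|e\|)
\]
with operators $\Theta_w$ of norm $O(\rho^{-c})$, independent of $p$. Let $W_g$ be the product of the words $w_{\Theta_w}$ of Lemma~\ref{l:oper}, followed by $g$. We first pad the lists and their words, so that all $W_g$ have the same length.

Then $E(W_g)$ minus the coboundary of $v$ has $m$-jet $O(\rho^N\|e\|)$. By (T2) its $C^{m+1}$ norm is $O(\rho^{-c}\|e\|)$. For large $m$ and $N$, Taylor's formula shows that its norm $\|\cdot\|_{s,\kappa}$ is $O(\rho^K\|e\|_{r,\kappa'})$, where we take $\kappa'<\kappa$.

If $e$ depends on $\theta$, apply this to $e$ and its $\theta$-derivatives, frozen at the initial phase. The phase changes by $O(\rho^{-c}|\nu|)$ along $W_g$. So, for a larger $r$, we get (b) with the factor $O(\rho^K+\rho^{-c}|\nu|)$.

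Now apply the same construction to the new alphabet, with $(r,\kappa')$ in place of $(s,\kappa)$. Continue $k$ times and substitute the words into each other. The errors of the innermost words form an error on the previous alphabet, with phase step $O(\rho^{K-c})$. Each substitution preserves coboundaries and multiplies the remainder by $O(\rho^{K-c})$. Tameness and (a) are preserved.
\end{proof}

\section{The map $F$}\label{s:F}
Put $s=kK$. Apply Proposition~\ref{p:corr} to $\cA_0$ with $\kappa=1/2$. We get an alphabet $\cA_1$ and the \emph{outer words} $W^1_g$. Choose $\kappa_1$ so that their frames send $\BB(\sqrt\rho)$ into $\BB(\rho^{\kappa_1})$. Apply the proposition to $\cA_1\cup\{\sigma^{\pm1}\}$ with $s$ and $\kappa_1$. We get an alphabet $\cA_2$ and the \emph{inner words} $W^2_g$. Fix $r$ exceeding $s$ and both resulting values of $r$ by at least $3$.

Choose $B\asymp\rho^{-K}$ divisible by the lengths of the outer and inner words. For $\ell\in\cA_1$ define the word of length $B$
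\[
U_\ell=W^2_\ell\,W^2_\sigma\,W^2_{\id}\cdots W^2_{\id}.
\]
Its $q$-th letter $U_\ell[q]$, $0\le q<B$, has a value $\omega_q$ of $\omega$ that does not depend on $\ell$. Put
\[
B_1=9B^2,\qquad B_2=B_1+1,\qquad T=BB_1B_2,\qquad\Pi=TB .
\]
Below we define a \emph{program} $(\ell_p)_{p\in\ZZ/T}$ of letters of $\cA_1$.

\subsection*{Columns}
Let $\eps\asymp B^{-4}$ be a power of $1/2$. Near the phase $\theta$ a dial has the local coordinate $\xi$ given by $z=e^{2\pi i\theta}(1+\eps\xi)$. Three horizontal real coordinates $\mathsf a,\mathsf b,\mathsf l$ serve as \emph{registers}. A register holds the integer $n$ and has local coordinate $\xi$ when its value is $10Rn+\xi$ with $|\xi|\le3R$. Elements of finite sets are encoded by integers.

For $(p,q)\in\ZZ/T\times\ZZ/B$, put the dials $P_0,P_1,P_2$ at the phases
\[
\theta_p=\big(p/B,\ p/(BB_1),\ p/(BB_2)\big),
\]
put $Q$ at the phase $q/B$, and put the registers at $0$. The \emph{column} $(p,q)$ is the set where the local coordinates of the dials and the horizontal real coordinates have modulus at most $2R+1$. The height is arbitrary. Letters act in these local coordinates.

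Write $p=j+BI$ with $0\le j<B$. \emph{Decoding} turns $P_1,P_2$ back by $j/(BB_1)$ and $j/(BB_2)$, where $j$ is read from $P_0$. After decoding, the phases of $P_1,P_2$ are $I/B_1$ and $I/B_2$. They determine $I$, since $B_1$ and $B_2$ are coprime.

\subsection*{Sweeps}
The map $F$ will be a composition $\mathbf f$ of \emph{simple maps} from a list $\cS$ of fixed cardinality. The first is the translation by $Me_d$, where $H=20R$ and $M=3H$. All others are time-one maps of bounded, possibly time-dependent, fields supported in a fixed ball $\BB(R_*)$.

Let $\beta$ be the time-one map of a compactly supported radial field on $\mathbb C$, such that $\beta(z)=2z$ for $|z|\le4R$ and $\beta^{\pm1}$ are $2$-Lipschitz. Let $A$ be a map of $\RR^d$ that is the identity when a given dial has modulus at least $4R$. A \emph{visit} subtracts $1$ from this dial, applies $\beta$ to it $\log_2(1/\eps)$ times, applies $A$, and undoes the first two operations. It acts as $A$ in the local coordinate at phase $0$, and trivially elsewhere.

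A \emph{sweep} over $n$ phases alternates $n$ visits with turns of the dial by $-1/n$, and then undoes the total turn. It applies a prescribed map $A_i$ at each phase $i/n$. Visits and sweeps for a pair of dials are defined in the same way.

With sweeps we can turn other dials, or add an integer to a register, depending on the phase of one dial and the value of one other register. These maps $A_i$ act fully when the relevant local coordinates have modulus at most $3R$, and trivially beyond $4R$. Each $A_i$ is a product of unit turns or unit additions. A condition on a register is reduced to the condition ``the register holds $0$'' by conjugating with its translations. So the cardinality of $\cS$ does not depend on the range of the register $\mathsf b$. Decoding is a sweep over $P_0$ that takes $O(B^2)$ simple maps.

We cut off the simple maps in two stages. Call \emph{carriers} the maps used only for conjugation: the translations, the maps $\beta$ and the turns between visits.
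\begin{itemize}
\item The fields of the other maps are multiplied by bump functions of the moduli of the coordinates not being visited. These equal $1$ on a box large enough for all the operations below to be exact on $\BB(R_0)$, with $R_0$ as in operation 1. The height of their supports depends only on $d$.
\item The fields of the carriers are multiplied by a slowly varying function of $|x|$, equal to $1$ on a much larger ball.
\end{itemize}
The carriers cancel, so a sweep is still exactly a product of conjugates of the $A_i$ with disjoint supports.

\subsection*{One step}
The map $F$ performs the following operations in order.
\begin{enumerate}
\item Raise the point by $V(x)$. This is the translation by $Me_d$ followed by a compactly supported map. Put $\eta=\rho/\Pi$. Let $V_1$ be an even function, nondecreasing on $[0,\infty)$, with bounded derivatives and $|V_1'|\le1/2$. On $[0,4R]$ it is $\eta$ times a fixed function, equal to $0$ on $[0,2R]$ and to $1$ on $[2R+1,4R]$. It is at least $4R$ on $[H,\infty)$ and equals $M$ on $[10H,\infty)$. Put $V=V_1(x_d)+(M-V_1(x_d))\chi(x')$, where $0\le\chi\le1$ vanishes on the columns and equals $1$ far away. Choose $R_0$, depending only on $d$, so that $V=M$ outside $\BB(R_0)$ and this ball contains the columns up to height $\pm10H$.

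\item Test $Q$, the horizontal real coordinates, $P_0$, and, after decoding, $P_1$ and $P_2$. Each test raises the point by $M(1-\phi)$. Here $0\le\phi\le1$ equals $1$ where the tested local coordinates, at some admissible phase, have modulus at most $2R$, and vanishes beyond $2R+1$. For a dial this is a raise by $M$ followed by a sweep. After the cutoff these maps are flows of the same vertical field, so a test never lowers a point.

\item Add $\ell_p$ to the register $\mathsf l$, as explained below. The dials are left undecoded.

\item Add $U_{\mathsf l}[q]$ to the register $\mathsf a$, by a sweep over $Q$.

\item Apply the letter held in $\mathsf a$ to the local coordinates. Inserting identities, we may assume that the $h$-th elementary factors of all gates involve the same dial. They are applied by one sweep over that dial. For $P_1$ and $P_2$ we decode before this sweep and undo the decoding after it. Lifts are applied by one more simple map controlled by $\mathsf a$.

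\item Subtract from $\mathsf a$, and then from $\mathsf l$, what was added in operations 4 and 3.

\item Turn the $P$-dials from $\theta_p$ to $\theta_{p+\omega_q}$, by a sweep over $Q$. Then turn $Q$ by $1/B$.

\item Apply the \emph{funnel}, defined below. It is supported in $\{x_d<-2H\}$ and lowers no point by more than $1$.
\end{enumerate}

\subsection*{The program}
We will divide $\mathbf f$ into $B_1B_2$ \emph{blocks}, each made of $O(\log B)$ simple maps, with a fixed number of block \emph{types}. For each type $b$ we form a word as follows. Replace the translation by $\tau^M$ and every other simple map by its word from Lemma~\ref{l:copy}. Pad with identity letters, and replace each letter $g$ by $W_g^1$. Since $O(\rho^{-c}\log B)\le B$, we can make the result a word $W_b$ of length exactly $B$. Set
\[
\ell_{j+BI}=W_{b(I)}[j],\qquad b(I)=\text{the type of the $I$-th block}.
\]
Operation 3 decodes, adds $b(I)$ to $\mathsf b$, adds $W_{\mathsf b}[j]$ to $\mathsf l$ by a sweep over $P_0$, subtracts $b(I)$ from $\mathsf b$, and undoes the decoding. So $\mathbf f$ must add or subtract the type of its own $I$-th block four times. This is done by the usual device of a self-printing program.

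Put $n=B_1B_2/9$. All other operations take $O(B^2\log B)$ simple maps. Padding with identities, we can write
\[
\mathbf f=w^1\,\mathcal R^+\,w^2\,\mathcal R^-\,w^3\,\mathcal R^+\,w^4\,\mathcal R^-\,w^5 .
\]
Each $w^h$ has $n$ simple maps, and each of these is a block. The part $\mathcal R^\pm$ must add $\pm b(I)$ to $\mathsf b$. It also has $n$ blocks, and we declare the type of its $i$-th block to be $(\pm,w^1[i],\dots,w^5[i])$. Thus the set of types is $\cS\cup(\{\pm\}\times\cS^5)$.

The type of this block determines the nine types $b(i+hn)$, $0\le h\le8$. The block makes nine visits to the pair $(P_1,P_2)$: if the pair shows the number $hn$, it adds $\pm b(i+hn)$ to $\mathsf b$. Then it decreases the number shown by $1$. When the $i$-th block starts, the pair shows $I-i$. Hence $\mathcal R^\pm$ adds exactly $\pm b(I)$. The next $w^h$ starts by turning the pair forward by $n$.

There is no circularity here. The list $\cS$ determines the types and their blocks, the blocks determine the words $W_b$, and these determine $w^1,\dots,w^5$.

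Starting in the column $(p,0)$, the next $B$ steps read the word $U_{\ell_p}$ and end in the column $(p+1,0)$. Indeed, the letters that are read after the first shift do not depend on $\mathsf l$. We call these $B$ steps a \emph{cycle}. A \emph{round} consists of the $\Pi$ steps from the column $(0,0)$ back to it. It passes through each column once.

\subsection*{The funnel}
Let $y_0$ be a point of the negative $x_d$-axis, depending only on $d$, such that operations 1--7 give the translation by $Me_d$ near $y_0$ and below it. Let $U$ be the ball of radius $1/4$ around $y_0$.

Follow the point $\rho y_0$ of the column $(0,0)$ backwards, treating all letters except the lifts as the identity. It descends along the axes of the columns. Let $z$ be its first position of height less than $-2H-1$. Lifts occur only in the word for the first simple map, so $z$ does not depend on the rest of the program.

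The funnel first contracts $U+Me_d$ towards its center by the factor $B^{-C_1}$, using $O(\log B)$ copies of a radial map supported in a unit ball. Then it translates the result to $z$ by a flow supported in a thin neighborhood of the segment. The exponent $C_1$ depends only on $d$ and is chosen in Lemma~\ref{l:tail}. Finally, $R_*>2R_0$ is chosen so that $\BB(R_*)$ contains all supports and $U$.

\begin{lem}\label{l:F}
\begin{enumerate}
\item[(a)] Every composition of consecutive simple maps of $\mathbf f$, and its inverse, is $O(B^C)$-Lipschitz on $\RR^d$.
\item[(b)] For $|x_d|\le10H$, operations 1--7 send the column $(p,q)$ into the column $(p+\omega_q,q+1)$. In local coordinates they are a \emph{kick} followed by the letter $U_{\ell_p}[q]$. The kick is a vertical diffeomorphism that lowers no point. It equals $x_d\mapsto x_d+V_1(x_d)$ for $|x'|\le2R$, so it is trivial on $\BB(2R)$.
\item[(c)] Let $\Phi$ be a prefix of $\mathbf f$, regarded as a map from the unit ball in the local coordinates of a column to $\RR^d$. Then $\Phi$ and $B^{-C}(D\Phi)^{-1}$ are bounded. Each such $\Phi$ is of one of two kinds:
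\begin{itemize}
\item[(P)] it depends on $p$, on the current letter, and smoothly on the phase $q/B$;
\item[(Q)] it depends on $q$, on $\ell_p$, and smoothly on the phase $\theta_p$.
\end{itemize}
The bounds include the derivatives in these phases.
\end{enumerate}
\end{lem}
\begin{proof}
There are at most $C$ sweeps. A product of visits with disjoint supports is $O(1/\eps)$-Lipschitz. The cut-off turns preserve $|x|$ and have bounded derivatives. Incomplete visits and the funnel contain $C\log B$ expanding or contracting maps with Lipschitz constants depending only on $d$. This gives (a). Statement (b) is the construction.

For (c), the $i$-th derivatives of $\beta^j$ are $O(2^{ij})$, and $2^j\le1/\eps$. So $\beta^j$ is bounded as a function of the local coordinate at any phase. The matrix $(D\beta^j)^{-1}$ is a product of $j$ bounded matrix functions of norm at most $2$, so its $i$-th derivatives are $O(2^jj^i)$. Turns are isometries, and the other maps that act nontrivially are bounded and $O(1)$ in number.

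The operations that sweep the $P$-dials do not involve $Q$. During them the registers hold only functions of $p$ and the current letter. They give the kind (P). During all other operations the $P$-dials are undecoded and not swept, the register $\mathsf b$ is empty, and $\mathsf l,\mathsf a$ are determined by $q$ and $\ell_p$. They give the kind (Q).
\end{proof}

\section{Renormalization contracts}\label{s:ren}
Let $f_1,f_2,\dots$ be the simple maps of $\mathbf f$ in order. A \emph{perturbation} is a tuple $\bh=(h_i)$ of $C^r$ fields supported in $\BB(20R_*)$ with $\|\bh\|_r=\max\|h_i\|_r\le\delta$. Let $F_\bh$ be the composition of the maps $f_i\circ(\id+h_i)$. By Lemmas~\ref{l:chain} and~\ref{l:F}(a), $F_\bh-F$ is negligible in $C^2$.

\begin{prop}\label{p:ren}
For every perturbation $\bh$ there are a perturbation $\bh'$ and an embedding $\Psi$ of $\BB(20R_*)$ into the column $(0,0)$, negligibly close to $y\mapsto\rho y$ in $C^r$, such that
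\[
F_\bh^{\Pi}\circ\Psi=\Psi\circ F_{\bh'}\quad\text{on }\BB(10R_*).
\]
If $\bh$ depends on a parameter, continuously differentiably in $C^{r-1}$, then so do $\bh'$ and $\Psi$, and
\[
\|\dot\bh'\|_{r-1}\le B^{C-k}\|\dot\bh\|_{r-1},\qquad\|\dot\Psi\|_{r-1}\le B^C\|\dot\bh\|_{r-1}.
\]
\end{prop}
\begin{proof}
Step 1: the linear part. Put $\delta'=\|\bh\|_{r-1}$. The first-order error of one step is $\sum\Phi^*h_i$. By Lemma~\ref{l:F}(c) it equals
\[
e^P(g,p,q/B)+e^Q(q,\ell_p,\theta_p),
\]
where $g$ is the current letter. Both terms are $O(B^C\delta')$ in $C^{r-1}$, jointly in the point and the phase.

Apply Proposition~\ref{p:corr} for the inner words to $e^P$, with $\nu=1/B$. The phase makes a full turn during a cycle. So the cycle that starts at $p$ gets from $e^P$ the error
\[
\ell_p^*\,v(p+1,0)-v(p,0)+O(B^{C-k}\delta')\quad\text{in the norm }\|\cdot\|_{s,\kappa_1}.
\]

Split the contribution of $e^Q$ to this cycle into the steps made at position $p$ and those made at position $p+1$. The latter come after $W^2_{\ell_p}$, and from there on the letters do not depend on $\ell_p$. So the contribution has the form
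\[
e'(\ell_p,\theta_p)+\ell_p^*\,e''(\ell_{p+1},\theta_{p+1}).
\]
Up to the coboundary of $e''(\ell_p,\theta_p)$, this is $(e'+e'')(\ell_p,\theta_p)$. It is an error on $\cA_1$ of size $O(B^C\delta')$, with phase step $O(1/B)$. Apply Proposition~\ref{p:corr} for the outer words to it.

Adding up, we get fields $v_p=O(B^C\delta')$, linear in $\bh$, at the positions $p\in\ZZ/T$ that separate outer words. The outer word $W_g^1$ running from $p$ to $p'$ has the total first-order error
\[
g^*v_{p'}-v_p+O(B^{C-k}\delta')\quad\text{in the norm }\|\cdot\|_{s,1/2}.
\]
Each $v_p$ is the sum of a polynomial and of $e''$, so also $\|v_p\|_r=O(B^C\delta)$.

Step 2: one gate. Use the chart $\id+v_p$ in the column $(p,0)$. In these charts the iterate of $F_\bh$ that reads $W_g^1$ has the form $g\circ(\id+u)$. Lemma~\ref{l:lin} applies by (T2) and Lemma~\ref{l:F}(c). On $\BB(\sqrt\rho/2)$ it gives
\[
\|u\|_r=O(B^C\delta),\qquad\|u\|_s=O(B^{C-k}\delta).
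\]
Passing to $y=x/\rho$ multiplies derivatives of order $j$ by $\rho^{j-1}$. For $j\le s$ use the second estimate. For $j>s$ use the first one and $\rho^s=O(B^{-k})$. In the coordinate $y$ we get $\|u\|_r=O(B^{C-k}\delta)$, with no loss of derivatives.

Step 3: one simple map. Apply Lemma~\ref{l:lin} to the word of $f_i$, using Lemma~\ref{l:copy}(a),(c). In the coordinate $y$, on $\BB(20R_*)$, the corresponding iterate of $F_\bh$ equals $f_i\circ(\id+h_i')$ with
\[
\|h_i'\|_r=O(B^{C-k}\delta+\rho^{N-1})=o(\delta).
\]
Multiply $h_i'$ by a fixed bump function supported in $\BB(20R_*)$ and equal to $1$ on $\BB(15R_*)$. Under the prefixes of $F_{\bh'}$, the ball $\BB(10R_*)$ stays in $\BB(15R_*)$. So the first claim holds with $\Psi(y)=(\id+v_0)(\rho y)$.

For the second claim, apply Step 1 to $\dot\bh$, and use the second pair of estimates of Lemma~\ref{l:lin} in Steps 2 and 3. The approximation error of Lemma~\ref{l:copy} does not depend on the parameter, so it contributes no additive term.
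\end{proof}

\section{Orbits between two scales}\label{s:out}
In this section $G=F_\bh$ and $G'=F_{\bh'}$. Both equal the translation outside $\BB(21R_*)$. An orbit that leaves this ball, forwards or backwards, moves to infinity along a vertical line. We say that it \emph{escapes}. Define the \emph{core}
\[
\mathcal N=\bigcup_{0\le j<\Pi}G^{-j}\Psi(\BB(R_0)).
\]

\begin{lem}\label{l:core}
There is $n_0$, independent of $\bh$, such that every point of $\BB(21R_*)\setminus\mathcal N$ escapes within $n_0$ steps forwards or backwards. A bounded full orbit of $G$ visits $\Psi(\BB(R_0))$ once every $\Pi$ steps, along the image of a bounded full orbit of $G'$.
\end{lem}
\begin{proof}
The factors of gates change the height only inside $\{|x_d|\le R\}$. So operations 2--8 lower a point by less than $3R-1$. Hence the gain of height in one step of $G$ is at least
\begin{equation}\label{e:H}
-3R\ \text{ always};\qquad \tfrac12\ \text{ if }|x_d|\ge H;\qquad M-3R\ \text{ if $|x_d|\le2H$ and $x$ is in no column}.
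\end{equation}
Consider any sequence satisfying \eqref{e:H} whose heights stay within given bounds for a long enough time in both directions. The first two conditions force $-H-3R\le x_d<H$. The third then forces $x$ to lie in a column, since $M-3R>2H+3R$.

So an orbit that does not escape for a long time runs through the columns in the prescribed order, and it avoids the funnel. We follow it during one round in local coordinates, ignoring negligible errors. There are three cases.

Case 1. The point is outside $\BB(R+2)$ at some moment. Gates are trivial outside $\BB(R)$, kicks fix $\BB(2R)$, and the exponent sums of $\tau$ are $O(1)$. So the point stays outside $\BB(R)$ during the whole round, and only kicks and lifts act. Since $\tau$ is monotone, the point rises at least as much as under $\tau^M$. This is $M\rho$ if $|x_d|\le3R-1$. For larger $|x_d|$ the kicks, each of size at least $\eta$, raise it by at least $2\rho/3$.

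In the other two cases there are no kicks. By (T1) and Proposition~\ref{p:corr}(a), the steps that read $W_g^1$ act as $g$.

Case 2. At the end of every piece from Lemma~\ref{l:copy}(b) we have $|x'|>3/4$. Then $Z$ always acts trivially, and all other gates are horizontal. The point rises by $M\rho$.

Case 3. At the end of some piece $|x'|\le3/4$. By Lemmas~\ref{l:copy} and~\ref{l:F}(a), the point is in $\Sigma$ at the ends of all pieces, and the round acts as $F_\rho$. If it starts outside $\BB(3R_*\rho)$, it rises by $M\rho$.

Consider the positions at the starts of rounds. Use the coordinate $y=\Psi^{-1}(x)$ on $\Psi(\BB(20R_*))$ and $y=x/\rho$ elsewhere. In $\BB(10R_*)$ they move by $G'$. Outside this ball the three cases apply. So these positions again satisfy \eqref{e:H}, and their heights are $O(1/\rho)$. Therefore they lie in columns at heights $|y_d|\le2H$, and hence in $\BB(R_0)$.
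\end{proof}

Put $D^\pm=\{|y'|\le2R_*,\ 3R_*\le\pm y_d\le8R_*\}$.

\begin{lem}\label{l:tail}
\begin{enumerate}
\item[(a)] Points of $\Psi(D^+)$ escape forwards, and points of $\Psi(D^-)$ escape backwards, within $B^C$ steps. The corresponding iterates of $G$ and their inverses have first and second derivatives at most $B^C$. The same bound holds for the iterates within one round that starts in $\Psi(\BB(10R_*))$.
\item[(b)] The forward orbit of every point of $U$ reaches $\Psi(U)$ without leaving $\BB(R_*)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemmas~\ref{l:chain} and~\ref{l:F}(a), it suffices to bound the number of steps and the first derivatives for $F$ itself. On $\Sigma$, in the absence of kicks, an incomplete round and its inverse have derivative at most $B^C$. This follows from (T1) and Lemmas~\ref{l:copy}(a) and~\ref{l:F}(a). An orbit from $\Psi(D^\pm)$ passes through four ranges of heights.

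For $|x_d|\le R+3$, each round is the translation by $M\rho e_d$ up to a negligible error in $C^1$. There are $O(1/\rho)$ such rounds.

For $R+2\le|x_d|\le4R-\frac12$, only the height changes. A round is composed of $\tau^M$ and of $\Pi$ kicks conjugated by bounded powers of $\tau$. Each kick is $\id+O(\eta)$ in $C^1$. So the round is $\id+O(\rho)$ in $C^1$, and it raises the point by at least $\rho/2$. There are $O(1/\rho)$ such rounds, and their composition and its inverse have derivative $O(1)$.

For $4R-1\le|x_d|\le H$, each step is $x_d\mapsto x_d+V_1(x_d)$ with $V_1\ge\eta$. The intervals between consecutive points are disjoint. By Denjoy's distortion estimate the derivative of an iterate is comparable to the ratio of the lengths of two such intervals. So it and its inverse are $O(1/\eta)$, and so is the number of steps.

For $|x_d|\ge H$, each step gains at least $R$. The range of heights where $F$ is not the translation depends only on $d$. So at most $C$ steps remain, each with derivative at most $B^C$. This proves (a).

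The first three ranges, continued down to the height of $z$, show that the forward $F$-orbit of $z$ arrives negligibly close to the point $\rho y_0$ of the column $(0,0)$. It does not meet the funnel again. Its derivative is at most $B^{C}$, with $C$ independent of $C_1$. Taking $C_1=C+2$ gives (b).
\end{proof}

\section{Proof of Theorem C}
From now on $\rho$ is fixed, and constants may depend on it. For a perturbation $\bh$, let $\bh^0=\bh$ and $\bh^{n+1}=(\bh^n)'$. Let $G_n$ and $\Psi_n$ be the corresponding maps and embeddings.

\emph{Property 1.} By Lemma~\ref{l:core}, a periodic orbit of $G_n$ of period $m$ gives one of $G_{n+1}$ of period $m/\Pi$. This cannot go on forever.

\emph{Property 2.} Take $\bh=0$. The maps $\Psi_n$ are uniform contractions of $\BB(20R_*)$ into $\BB(R_0)$. So the images of $\Psi_0\circ\dots\circ\Psi_n$ shrink to a point $z_*$. By Lemma~\ref{l:tail}(b), Proposition~\ref{p:ren} and induction, the orbit of any $x\in U$ reaches $\Psi_0\circ\dots\circ\Psi_n(U)$ without leaving $\BB(R_*)$. It takes at least $\Pi^n$ steps to do so. Thus this orbit is bounded and accumulates at $z_*$.

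If $y\in\BB(R_0)$ escapes forwards under $G_{n+1}$, its orbit passes through $D^+$. By Lemma~\ref{l:tail}(a), $\Psi_n(y)$ then escapes under $G_n$. So the points $\Psi_0\circ\dots\circ\Psi_n(4R_*e_d)$ escape, and they tend to $z_*$.

\emph{Property 3.} The given diffeomorphism is $F_\bh$, where only $h_1$ is nonzero. Consider the path $t\bh$, $0\le t\le1$, and its renormalizations. All objects below depend continuously on $t$, and all bounds are uniform in $t$. Put
\[
e_n=(DG_n)^{-1}\dot G_n,\qquad\pa_n\xi=G_n^*\xi-\xi .
\]
By Proposition~\ref{p:ren}, $\|\dot\bh^n\|_{r-1}$ and $\|e_n\|_1$ are $O(\mu^n)$ with $\mu=B^{C-k}$. We will solve $\pa_0\xi=e_0$.

Step 1: fields that vanish on the core. Let $w$ be a $C^1$ field supported in $\BB(21R_*)$ that vanishes on the core of $G_n$. Take a large $n_1$. Let $\chi$ be a smooth function of the height of $G_n^{n_1}(x)$, equal to $0$ below $22R_*$ and to $1$ above $23R_*$. Put $w^+=\chi w$ and $w^-=w-w^+$. By Lemma~\ref{l:core} the support of $w^+$ escapes forwards, and that of $w^-$ backwards, in uniformly bounded time. The locally finite sum
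\begin{equation}\label{e:sum}
\sum_{j\ge1}(G_n^j)_*w^+-\sum_{j\ge0}(G_n^j)^*w^-
\end{equation}
solves $\pa_n\xi=w$, and its $C^1$ norm is $O(\|w\|_1)$.

Step 2: passing to the next scale. Let $\zeta$ be a bump function supported in $\BB(R_*)$ and equal to $1$ on $\BB(R_0)$. The embeddings $\Gamma_j=G_n^{-j}\circ\Psi_n$, $0\le j<\Pi$, of $\BB(4R_*)$ have images in different columns. They satisfy
\[
G_n\Gamma_j=\Gamma_{j-1}\quad(j\ge1),\qquad G_n\Gamma_0=\Gamma_{\Pi-1}G_{n+1}.
\]
Let $v=\dot\Gamma_j\circ\Gamma_j^{-1}$ on these images, cut off outside the images of $\BB(3R_*)$. Differentiating the two identities in $t$ gives $e_n=\pa_nv+(\Psi_n)_*e_{n+1}$ on the core. So Step 1 applies to $\zeta e_n-\pa_nv-(\Psi_n)_*(\zeta e_{n+1})$. We obtain fields $\xi_n$ with
\begin{equation}\label{e:rec}
\zeta e_n=\pa_n\xi_n+(\Psi_n)_*(\zeta e_{n+1}),\qquad\|\xi_n\|_1=O(\mu^n).
\end{equation}
Let $\mathcal X_n$ be the space of fields $\xi$ of finite $C^1$ norm that vanish off the $G_n$-orbits through $\BB(R_*)$ and have $\pa_n\xi$ supported in $\BB(R_*)$. Then $\xi_n\in\mathcal X_n$.

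Step 3: returning to the previous scale. We construct operators $\cT_n:\mathcal X_{n+1}\to\mathcal X_n$ with
\[
\pa_n\cT_n\xi=(\Psi_n)_*\pa_{n+1}\xi,\qquad\|\cT_n\|\le B^C .
\]
Let $\alpha$ be a smooth function of $y_d$, equal to $1$ for $|y_d|\le5R_*$ and to $0$ for $|y_d|\ge6R_*$. For $\xi\in\mathcal X_{n+1}$ we have $\pa_{n+1}\xi=\pa_{n+1}(\alpha\xi)+u^++u^-$, where $u^\pm$ are supported in $D^\pm$. Define $\cT_n\xi$ as the sum of
\[
\sum_{0\le j<\Pi}(G_n^j)^*(\Psi_n)_*(\alpha\xi)
\]
and of \eqref{e:sum} with $w^\pm=(\Psi_n)_*u^\pm$. Under $\pa_n$ the first sum telescopes to $(\Psi_n)_*\pa_{n+1}(\alpha\xi)$, which gives the identity. By Lemma~\ref{l:tail}(a), each term has $C^1$ norm at most $B^C\|\xi\|_1$, and at most $B^C$ terms are nonzero at any point. This gives the bound.

Step 4: summation. The exponents $C$ do not depend on $k$. So for large $k$ we have $B^C\mu<1/2$, and the series
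\[
\xi_0+\cT_0\xi_1+\cT_0\cT_1\xi_2+\cdots
\]
converges in $C^1$. By \eqref{e:rec}, its image under $\pa_0$ is $\zeta e_0$. Add the solution from Step 1 for $(1-\zeta)e_0$. We get a field $\xi=\xi_t$, of bounded $C^1$ norm and supported in $\{|x'|\le21R_*\}$, with
\[
\dot G_0+DG_0\,\xi=\xi\circ G_0 .
\]
Let $\mathcal H_t$ be its flow. Then $F_{t\bh}\circ\mathcal H_t$ and $\mathcal H_t\circ F$ solve the same differential equation with the same initial condition. So $\mathcal H_1$ is the required conjugacy. \qed

\section{Proof of Theorem A}
We use three known results.
\begin{itemize}
\item Every closed manifold carries a Morse--Smale gradient flow \cite{Sma}.
\item Every diffeomorphism $C^1$-close to a Morse--Smale one is conjugate to it by a homeomorphism close to the identity \cite{PS}.
\item Let $S$ be a compact subset of a manifold. A topological embedding of a neighborhood of $S$ that is close enough to the inclusion agrees on $S$ with a compactly supported homeomorphism close to the identity \cite[Theorem~5.1]{EK}.
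\end{itemize}

Let $\phi$ be the time-one map of a Morse--Smale gradient flow on $X$. Take a small transversal disc whose closure consists of points going from one source to one sink. Its orbit is an open invariant set, which we identify with $\RR^d$ so that $\phi$ is the translation by $Me_d$. The closure in $X$ of a vertical cylinder adds only the source and the sink. Hence a homeomorphism of $\RR^d$ with bounded displacement, supported in such a cylinder, extends by the identity to $X$.

Let $f=F$ on $\RR^d$ and $f=\phi$ elsewhere. The periodic points of $f$ are the finitely many fixed points of $\phi$. The $\omega$-limit set of a point of $U$ is a compact subset of $\RR^d$, so it contains a recurrent point. This point lies in $\Omega(f)$ and is not a limit of periodic points. By the shadowing lemma it would be such a limit if $\Omega(f)$ were hyperbolic. So both parts of Axiom A fail.

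Let $r_0$ be the number $r$ of Theorem C, and let $g$ be $C^{r_0}$-close to $f$. Take $g_1$ close to $f$, equal to $g$ on $\BB(10R_*)$ and to $f$ outside $\BB(19R_*)$. By Theorem C, $g_1$ is conjugate to $f$ on $X$. It remains to conjugate $g_1$ to $g$.

The map $J=f^{-1}\phi$ is supported in the closure of $\BB(2R_*)$. The maps $\phi_1=g_1J$ and $\phi_2=gJ$ are close to $\phi$ and coincide on $\BB(10R_*)$. So $h\phi_1=\phi_2h$ for some homeomorphism $h$ close to the identity. On $\BB(10R_*)$ the map $h^{-1}$ commutes with $\phi_1$. Therefore it descends to an embedding, close to the inclusion, of the image of $\BB(5R_*)$ in the manifold $\RR^d/\phi_1$.

Extend this embedding from the image of the closure of $\BB(3R_*)$ to a compactly supported homeomorphism close to the identity. Lift it to a homeomorphism $h'$ of $X$ that commutes with $\phi_1$ and equals $h^{-1}$ on $\BB(3R_*)$. Then $hh'$ conjugates $\phi_1$ to $\phi_2$ and is the identity on the support of $J$. So it commutes with $J$ and conjugates $g_1$ to $g$.

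Thus $f$ is $C^{r_0}$ structurally stable, and hence $C^r$ structurally stable for all $r\ge r_0$. \qed

\section{Proof of Corollary B}
Let $\Lambda\subset\RR^d$ be the compact set of points with bounded full $F$-orbits. Every $\omega$-limit set of $f$ lies in $\Lambda\cup\operatorname{Fix}\phi$. Let $h$ conjugate $f$ to a nearby map $g$. Then $A_M(g)\subset h(\Lambda\cup\operatorname{Fix}\phi)$.

The open set $h(U)$ has positive measure, and all its orbits accumulate at $h(z_*)$. So $h(z_*)\in A_M(g)$. Points arbitrarily close to $z_*$ escape, and their orbits pass through the compact set
\[
\{|x'|\le2R_*,\ 3R_*\le x_d\le4R_*\}.
\]
The image of this set under $h$ is disjoint from $A_M(g)$. Hence $A_M(g)$ is Lyapunov unstable. \qed

\section{What if time is continuous?}
Consider the suspension of $f$. A vector field $C^r$-close to it has a return map $C^r$-close to $f$, so for $r\ge r_0$ the two flows are topologically equivalent. The suspension has finitely many closed orbits and a recurrent orbit that is not closed. Thus the $C^r$ stability conjecture also fails for nonsingular flows, for large $r$, in every dimension at least $14$.

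\end{document}
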